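# The heat trace of the fractional Laplacian on a domain: a complete expansion and Kac's formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the heat trace and the heat content of the Dirichlet fractional Laplacian on a smooth domain have complete small-time asymptotic expansions, for every order $\alpha\in(0,2)$ and in every dimension. In dimension at least two, only two terms were known. We compute the third term of the trace for Euclidean domains. In the plane it is $\alpha^2\chi(\Omega)/24$, so one can hear the number of holes of a fractional drum. For irrational $\alpha$ we also identify the non-local coefficients of the integer powers of $t$. Finally, we prove Anghel's conjecture that the heat kernel of a real power of a Laplacian on a closed manifold is polyhomogeneous.

## 1. Introduction

Fix $r\in(0,1)$ and put $\alpha=2r$. Let $M$ be either $\mathbb R^d$ or a closed connected Riemannian manifold of dimension $d\ge1$. Let $L=\Delta+V$, where $\Delta\ge0$ is the Laplacian and $V\ge0$ is smooth, and constant if $M=\mathbb R^d$. Unless stated otherwise, $\Omega\subset M$ is the interior of a compact $d$-dimensional submanifold with nonempty smooth boundary.

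The *Dirichlet*, or *restricted*, fractional Laplacian $A$ is the self-adjoint operator on $L^2(\Omega)$ defined by the closure of the form $\|L^{r/2}u\|^2_{L^2(M)}$ on $C_c^\infty(\Omega)$. For $L=\Delta$ on $\mathbb R^d$, the semigroup $e^{-tA}$ is that of the isotropic $\alpha$-stable process killed on leaving $\Omega$. We study the heat trace and the heat content,
$$Z(t)=\operatorname{Tr}e^{-tA},\qquad Q(t)=\langle 1,e^{-tA}1\rangle_{L^2(\Omega)} .$$

### Previous results

For $r=1$, the complete expansion of $Z$ is due to Seeley [Se] and Greiner [Gre]. For planar domains its constant term is $\chi(\Omega)/6$, as predicted by Kac [K2] and proved by McKean and Singer [MS].

For $r<1$ and no boundary, complete expansions are given in [DG, Gr1, BM, An]. Anghel [An] determined which terms occur and which coefficients are non-local. She also conjectured that the heat kernel is polyhomogeneous on a blow-up space depending on $r$, and proved this for $r=1/2$.

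With a boundary, $A$ is not a function of the Dirichlet Laplacian, so the method of [BM, An] does not apply. The operator also lies outside the Boutet de Monvel calculus, and its heat equation has limited boundary regularity [Gr2]. To our knowledge, the best previous results are the following, all in $\mathbb R^d$.

* Blumenthal and Getoor [BG] found the first term of $Z$. Bañuelos and Kulczycki [BK] found the second for $C^{1,1}$ domains, with remainder $O(t^{(2-d)/\alpha})$. There are also two-term results for Lipschitz domains [BKS], eigenvalue sums [FG] and the counting function [Iv].
* Two terms of $Q$ are known. This was completed by Park and Song [PS], who state their expectation that a three-term expansion holds for $d\ge2$.
* On an interval, finitely many further terms are known for the eigenvalues [Kw, Zh] and for $Q$ [Pa].

For truncated Wiener–Hopf operators with regular symbols, the related Szegő expansions were developed by Kac [K1], Roccaforte [Ro] and Widom [Wi].

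### New results

For $\gamma\in\mathbb R$, let $\ell(\gamma)$ be the number of the progressions
$$-d+\mathbb N_0,\quad \alpha+\mathbb N_0,\quad 2\alpha+\mathbb N_0,\quad 3\alpha+\mathbb N_0,\ \dots\tag{1}$$
that contain $\gamma$.

**Theorem 1 (complete expansion).** *There are polynomials $P_\gamma$ of degree less than $\ell(\gamma)$ such that*
$$Z(t)\sim\sum_{\ell(\gamma)\ge1}t^{\gamma/\alpha}P_\gamma(\log t),\qquad t\searrow0 .$$
*In particular, for irrational $\alpha$,*
$$Z(t)\sim\sum_{j\ge0}a_j\,t^{(j-d)/\alpha}+\sum_{k\ge1}\sum_{j\ge0}b_{k,j}\,t^{k+j/\alpha}.\tag{2}$$
*The same statements hold for $Q(t)$, with $d$ replaced by $0$ in (1) and (2).*

Since $\ell(0)=1$, there is no logarithm at order $t^0$. Taking the Mellin transform shows that $\zeta_A(z)=\operatorname{Tr}A^{-z}$ continues meromorphically to $\mathbb C$ and is regular at $0$. Thus $A$ has a zeta-regularized determinant.

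Let $S_1$ be the positive random variable with $\mathbb Ee^{-\lambda S_1}=e^{-\lambda^r}$, and let $\mathsf g$ be an independent Gamma variable of shape $1/2$ and scale $1$. Let $Y_0,Y_1,Y_2$ be independent copies of $(\mathsf g/S_1)^r$. Write $H$ for the sum of the principal curvatures of $\partial\Omega$, positive for a ball.

**Theorem 2 (the third term).** *Let $L=\Delta$ on $\mathbb R^d$, $d\ge2$, and let $\Omega$ be a bounded $C^{1,1}$ open set. Then*
$$Z(t)=t^{-d/\alpha}\Big(C_0|\Omega|-C_1|\partial\Omega|\,t^{1/\alpha}+C_2\,t^{2/\alpha}\!\int_{\partial\Omega}H+o(t^{2/\alpha})\Big),$$
*where*
$$C_j=\frac{r^j\sqrt\pi}{(j+1)!\,(4\pi)^{d/2}\,\Gamma(\frac{d+1}2)}\;\mathbb E\big[(Y_0+\dots+Y_j)^{(d-j)/\alpha}\big]>0 .$$
*In particular, for $d=2$,*
$$Z(t)=C_0|\Omega|\,t^{-2/\alpha}-C_1|\partial\Omega|\,t^{-1/\alpha}+\frac{\alpha^2}{24}\,\chi(\Omega)+o(1).$$

Hence the spectrum of $A$ on a connected planar domain determines its number of holes. Setting $\alpha=2$ gives Kac's constant. For $\alpha=1$ we have $\mathbb EY_0=2/\pi$ and $\mathbb EY_0^2=1$, so
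$$Z(t)=\frac{|\Omega|}{2\pi t^2}-\frac{|\partial\Omega|}{2\pi^2t}+\frac{\chi(\Omega)}{24}+o(1).$$

To describe the second sum in (2), let $p_s(x,y)$ be the kernel of $e^{-sL}$ and put
$$c=\frac1{\Gamma(1-r)},\qquad \nu(ds)=cr\,s^{-1-r}ds,\qquad J_w(x,y)=\int_0^\infty p_s(x,y)\min(s,1)^w\,\nu(ds).$$
Off the diagonal, $J=J_0$ is the jump kernel of $L^r$.

**Theorem 3 (non-local terms).** *Let $\alpha$ be irrational.*

*(a) For $n\ge1$, the function*
$$T_n(w)=\int_{\Omega^n}J_w(x_1,x_2)J_w(x_2,x_3)\cdots J_w(x_n,x_1)\,dx,$$
*defined for large $\operatorname{Re}w$, continues meromorphically to $\mathbb C$. It is regular at $0$, and $b_{n,0}=T_n(0)/n!$. In particular, if $\Omega_1,\Omega_2$ have disjoint closures, then*
$$b_{2,0}(\Omega_1\cup\Omega_2)=b_{2,0}(\Omega_1)+b_{2,0}(\Omega_2)+\iint_{\Omega_1\times\Omega_2}J^2 .$$

*(b) If moreover $L=\Delta$ on $\mathbb R^d$ and $\alpha>1$, then $b_{2,1}(\Omega_1\cup\Omega_2)<b_{2,1}(\Omega_1)+b_{2,1}(\Omega_2)$.*

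By (b), mixed exponents $k+j/\alpha$ with $k,j\ge1$ do occur. They are absent on closed manifolds. Anghel's conjecture is proved separately, as Proposition 8.

### Method

We write $e^{-tA}$ as an average over the jumps $s_1>s_2>\cdots$ of a stable subordinator. The quantity being averaged is, up to a power and a negligible error, a smooth function of
$$\sqrt{s_1},\ \sqrt{s_2/s_1},\ \dots,\ \sqrt{s_N/s_{N-1}}$$
on the closed cube $[0,1]^N$. These variables produce the first $N$ progressions in (1). No boundary regularity theory for $A$ is needed.

Ordering the scales and passing to their ratios is borrowed from Hepp's treatment of Feynman integrals [He]. The use of convex hulls in Theorem 2 follows an idea of Kac [K1, K2].

## 2. Subordination

Let $B$ be the diffusion with generator $-L$, killed at rate $V$. For a compact set $R\subset[0,\infty)$ with $\min R=0$ and $\max R=T>0$, define an operator on $L^2(\Omega)$ by
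$$K(R)f(x)=\mathbb E_x\big[f(B_T);\ B_u\in\Omega\text{ for all }u\in R\big].$$
It is a contraction whose kernel lies between $0$ and $p_T$, so it is Hilbert–Schmidt. Put $P_s=1_\Omega e^{-sL}1_\Omega$. The Markov property gives
$$K\big(R\cup(T+s+R')\big)=K(R)\,P_s\,K(R'),\qquad s\ge0.\tag{3}$$
Thus, if $R$ has a gap of length $s$, the trace norm of $K(R)$ satisfies
$$\|K(R)\|_1\le\operatorname{Tr}P_s\le C(1+s^{-d/2}).\tag{4}$$

Let $S$ be an independent $r$-stable subordinator. Its Lévy measure is $\nu$. The Feller process $B\circ S$ has semigroup $e^{-tL^r}$, and killing it on leaving $\Omega$ gives $e^{-tA}$ [FOT, §4.4]. By quasi-left-continuity, almost every path that stays in $\Omega$ during $[0,t]$ stays at positive distance from $\partial\Omega$. Hence
$$e^{-tA}=\mathbb E\,K(\mathcal R_t),\qquad \mathcal R_t=\overline{\{S_u:0\le u\le t\}} .$$

Let $\tau_1<\tau_2<\cdots$ be the points of a unit Poisson process on $(0,\infty)$, and let $U_1,U_2,\dots$ be independent uniform variables on $[0,1]$. Since $\nu(s,\infty)=cs^{-r}$, the jumps of $S$ on $[0,t]$ can be realized as
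$$s_i=(ct/\tau_i)^{1/r},\quad\text{occurring at the times }tU_i.\tag{5}$$
These are the gap lengths of $\mathcal R_t$. As $\mathbb Es_1^{-d/2}<\infty$, (4) and Fubini's theorem give
$$Z(t)=\mathbb E\operatorname{Tr}K(\mathcal R_t),\qquad Q(t)=\mathbb E\langle1,K(\mathcal R_t)1\rangle.\tag{6}$$

## 3. Four lemmas

If $M$ is closed, put $M_0=M$ and embed $M$ isometrically in some $\mathbb R^D$. If $M=\mathbb R^d$, put $D=d$ and let $M_0$ be a closed ball whose interior contains $\overline\Omega$. Differences of points are taken in $\mathbb R^D$, and $\mathcal S$ denotes Schwartz space.

**Lemma 4.** *The kernels $p_s$, $s\ge1$, are bounded in $C^\infty(M_0^2)$. There is $\kappa\in C^\infty([0,1]\times M_0^2;\mathcal S(\mathbb R^D))$ such that*
$$p_{\epsilon^2}(x,y)=\epsilon^{-d}\,\kappa\Big(\epsilon,x,y,\frac{y-x}\epsilon\Big),\qquad 0<\epsilon\le1 .$$

*Proof.* On $\mathbb R^d$ the kernel is explicit. On a closed manifold, the first claim follows from the spectral theorem and elliptic regularity. The Minakshisundaram–Pleijel expansion [BGV, Ch. 2] and Borel's lemma give
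$$p_s=s^{-d/2}e^{-\operatorname{dist}(x,y)^2/4s}a(s,x,y)+b(s,x,y).$$
Here $a$ and $b$ are smooth up to $s=0$, $a$ is supported as close to the diagonal as we wish, and $b$ vanishes to infinite order at $s=0$.

By Hadamard's lemma, near the diagonal $\operatorname{dist}(x,y)^2=g_{x,y}(y-x)$ for a smooth family of positive definite quadratic forms $g_{x,y}$ on $\mathbb R^D$. Take
$$\kappa=e^{-g_{x,y}(\xi)/4}a(\epsilon^2,x,y)+\epsilon^d\,b(\epsilon^2,x,y)\chi(\epsilon\xi),$$
where $\chi\in C_c^\infty(\mathbb R^D)$ equals $1$ on $M_0-M_0$. ∎

### Clusters of small jumps

The condition $B(\eta^2R)\subset\Omega$ does not depend smoothly on $\eta$. The next lemma replaces it by a smooth random change of variables, uniformly in $R$.

Let $\mathfrak R$ be the family of compact subsets of $[0,1]$ containing $0$ and $1$. For $R\in\mathfrak R$ and $\eta>0$, let $\mu_{R,\eta}$ be the measure $K(\eta^2R)(x,y)\,dx\,dy$ on $\Omega^2$.

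**Lemma 5.** *For each $R\in\mathfrak R$ there are random smooth maps $\Psi^\pm:[0,\infty)\times M_0\to M_0$ and $w:[0,\infty)\times M_0\to\mathbb R$ with the following properties.*

1. *$\Psi^\pm(0,z)=z$.*
2. *Every moment of every $C^k$ norm of $\Psi^\pm$ and $w$ is bounded independently of $R$.*
3. *For all $k$, all $\eta>0$ and all bounded Borel $f$ on $M_0^2$,*
$$\Big|\int f\,d\mu_{R,\eta}-\mathbb E\int_\Omega f\big(\Psi^-(\eta,z),\Psi^+(\eta,z)\big)\,w(\eta,z)\,dz\Big|\le C_k\,\eta^k\sup|f|,$$
*with $C_k$ independent of $R$.*

*Proof.* Let $n$ be the signed distance to $\partial\Omega$, positive in $\Omega$. Fix a small $\delta>0$, and put $\mathcal C=\{|n|\le2\delta\}$ and $\mathcal U=\{n\ge-2\delta\}$. All auxiliary functions and vector fields below are cut off away from $\mathcal U$, so that they are compactly supported in the interior of $M_0$.

*Step 1: removing the normal drift.* Choose smooth $\chi_0,\chi_1$ with values in $[0,1]$ such that $\chi_0^2+\chi_1^2=1$ near $\mathcal U$, $\chi_1=1$ near $\mathcal C$, and $n$ is smooth near $\operatorname{supp}\chi_1$. Let $E_1,\dots,E_D$ be the projections to $TM$ of the standard basis of $\mathbb R^D$. Put $X_1=\chi_1\nabla n$, and let $X_2,X_3,\dots$ list the fields
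$$\chi_1\big(E_b-\langle E_b,\nabla n\rangle\nabla n\big)\quad\text{and}\quad\chi_0E_b,\qquad b=1,\dots,D.$$
Near $\mathcal U$, the tensor $\sum X_a\otimes X_a$ is the inverse metric. Hence $-L=\sum X_a^2+X-V$ there, for some vector field $X$.

By integrating along normal geodesics, choose a smooth $\phi$ with $2\langle\nabla\phi,\nabla n\rangle=-Xn$ on $\mathcal C$. With $X_0=X+2\nabla\phi$ and a smooth function $V'$, we get
$$-e^{-\phi}Le^{\phi}=\sum_{a\ge1}X_a^2+X_0+V'\quad\text{on }\mathcal U.$$
On $\mathcal C$ we have
$$X_1n=1,\qquad X_an=0\quad(a\ne1).\tag{7}$$

*Step 2: a smooth flow.* Let $W^a$ be independent real Brownian motions with variance $2u$ at time $u$. For $0\le\eta\le2$, solve the Stratonovich equation
$$d\Xi_u=\eta\sum_{a\ge1}X_a(\Xi_u)\circ dW^a_u+\eta^2X_0(\Xi_u)\,du,\qquad \Xi_0=x,$$
and put
$$\lambda(\eta,x)=\exp\Big(\phi(x)-\phi(\Xi_1)+\eta^2\int_0^1V'(\Xi_u)\,du\Big).$$
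The weight $\lambda$ is uniformly bounded. By the theory of stochastic flows [Ku, Ch. 4], with $\eta$ treated as an extra coordinate, $\Xi_1$ and $\lambda$ are smooth in $(\eta,x)\in[0,2]\times M_0$, and their $C^k$ norms have all moments.

By the Feynman–Kac formula, on surviving paths that stay in the interior of $\mathcal U$, the law of $(B_{\eta^2u})_{u\le1}$ is the law of $\Xi$ weighted by $\lambda$.

*Step 3: the constraint.* Put $m=-\min_RW^1\ge0$, and let $\theta_s$ be the flow of $X_1$. Fix $x\in\Omega$ and $\eta\le1$. Outside an event of probability $O(\eta^k)$, uniformly in $x$,
$$\sup_{u\le1}\operatorname{dist}(\Xi_u,x)<\delta\quad\text{and}\quad\eta\sup_{u\le1}|W^1_u|<\delta .$$
We claim that when these inequalities hold,
$$\Xi(R)\subset\Omega\iff\theta_{-\eta m}(x)\in\Omega .$$
If $n(x)\ge\delta$, both statements are true. If $n(x)<\delta$, the path stays in $\mathcal C$, and (7) gives $n(\Xi_u)=n(x)+\eta W^1_u$. Both statements then say that $n(x)>\eta m$.

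The probability that $B$ travels distance $\delta$ by time $\eta^2$ is also $O(\eta^k)$. Since $\theta_s\Omega\subset\Omega$ for $s\ge0$, we obtain
$$\int f\,d\mu_{R,\eta}=\mathbb E\int_{\theta_{\eta m}\Omega}f\big(x,\Xi_1(\eta,x)\big)\lambda(\eta,x)\,dx+O(\eta^k\sup|f|).$$
Substitute $x=\theta_{\eta m}z$. This gives property 3 for $\eta\le1$, with
$$\Psi^-=\theta_{\eta m}z,\qquad\Psi^+=\Xi_1(\eta,\Psi^-),\qquad w=\lambda(\eta,\Psi^-)\operatorname{Jac}\theta_{\eta m}(z).$$
The $C^k$ norm of $(\eta,z)\mapsto\theta_{\eta m}z$ on $[0,2]\times M_0$ is at most $Ce^{Cm}$, and $m\le\sup_{[0,1]}|W^1|$. This gives property 2 on $[0,2]\times M_0$.

Finally, replace $\eta$ in these formulas by a smooth $[0,2]$-valued function of $\eta$ that equals $\eta$ on $[0,1]$ and is constant on $[2,\infty)$. For $\eta\ge1$, property 3 holds because both measures have bounded mass. ∎

### Integrals with several scales

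For $\rho\in[0,1]^N$, put $\epsilon_i=\rho_1\cdots\rho_i$. Consider a finite oriented graph with vertex set $\mathcal V$ and edges $e_1,\dots,e_q$, where $q\le N$. Loops and multiple edges are allowed, and cycles are understood without regard to orientation. For $z\in M_0^{\mathcal V}$, let $\partial_iz\in\mathbb R^D$ be the value of $z$ at the head of $e_i$ minus its value at the tail.

**Lemma 6.** *For $F\in C^\infty([0,1]^N\times M_0^{\mathcal V};\mathcal S(\mathbb R^{Dq}))$ and $\rho\in(0,1]^N$, put*
$$I(\rho)=(\epsilon_1\cdots\epsilon_q)^{-d}\int_{\Omega^{\mathcal V}}F\Big(\rho,z,\frac{\partial_1z}{\epsilon_1},\dots,\frac{\partial_qz}{\epsilon_q}\Big)\,dz .$$

*(a) If the graph has no cycle, $I$ extends smoothly to $[0,1]^N$.*

*(b) If it has no cycle after $e_1$ is removed, $\rho_1^dI$ extends smoothly to $[0,1]^N$.*

*Each $C^k$ norm of the extension is bounded by a continuous seminorm of $F$.*

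*Proof.* We use induction on $q$. The case $q=0$ is clear. So is (b) when $q=1$ and $e_1$ is a loop. In all other cases $e_q$ joins two distinct vertices, whose variables we call $x$ and $y$. Write $\xi_i=\partial_iz/\epsilon_i$.

Cover $\overline\Omega$ by finitely many charts $O_a\cong\mathbb R^d$ contained in $M_0$, in each of which $\Omega$ is either the whole space or the half-space $\{x^d>0\}$. Write $1=\chi_0+\sum_{a\ge1}\chi_a$ on $\overline\Omega{}^2$, where $\chi_a\in C_c^\infty(O_a^2)$ and $\chi_0\in C^\infty(M_0^2)$ vanishes near the diagonal. Insert this partition in the variables $(x,y)$.

*The term $\chi_0$: delete $e_q$.* On its support $|y-x|$ is bounded below. Since $F$ decreases rapidly,
$$\epsilon^{-d}\chi_0(x,y)\,F(\rho,z,\xi_1,\dots,\xi_{q-1},\partial_qz/\epsilon)$$
is smooth up to $\epsilon=0$, with values in $\mathcal S(\mathbb R^{D(q-1)})$. Setting $\epsilon=\rho_1\cdots\rho_q$ gives an integral of the same type for the graph without $e_q$.

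*The terms $\chi_a$, $a\ge1$: contract $e_q$.* Split the integral into the parts $y^d>x^d$ and $x^d>y^d$. They are treated in the same way, so consider the first. In the chart, write $y=x+\epsilon_qv$ with $v^d>0$. Then $x\in\Omega$ implies $y\in\Omega$. The domain of integration becomes $\{x\in\Omega,\ v^d>0\}$, which does not depend on $\rho$. The Jacobian is $\epsilon_q^d$ times a smooth function, and it cancels $\epsilon_q^{-d}$.

On the support of $\chi_a$, we have $\xi_q=\mathsf M(x,\epsilon_qv)v$ for a smooth matrix $\mathsf M$, and $|\xi_q|\asymp|v|$. Let $\xi'_i$, $i<q$, be the edge variables of the graph in which $y$ has been identified with $x$. Then
$$\xi_i=\xi'_i+\varsigma_i\,\rho_{i+1}\cdots\rho_q\,\xi_q,\qquad\varsigma_i\in\{0,\pm1\}.$$
In particular $|\xi'|+|v|\le C|\xi|$. The integrand is therefore a smooth function of $\rho$, the remaining vertex variables, $\xi'$ and $v$. All its derivatives decrease rapidly in $(\xi',v)$, uniformly for $\rho\in[0,1]^N$. Integrating over $\{v^d>0\}$ gives an integral of the same type for the contracted graph.

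Both operations preserve the hypothesis of (a) or (b), and the new amplitudes depend continuously on $F$. The induction hypothesis finishes the proof. ∎

The last lemma is an elementary push-forward statement.

**Lemma 7.** *Let $\beta_1,\dots,\beta_N\in\mathbb R$, and let $\ell'(\gamma)$ be the number of $i$ with $\gamma\in\beta_i+\mathbb N_0$. For $G\in C^\infty([0,1]^N)$ and $x>0$, put*
$$\varphi_G(x)=\int_{(0,1)^{N-1}}1_{\{\rho_1<1\}}\,G(\rho)\prod_{i=1}^N\rho_i^{\beta_i}\ \frac{d\rho_2\cdots d\rho_N}{\rho_2\cdots\rho_N},\qquad\rho_1=\frac x{\rho_2\cdots\rho_N}.$$
*If $\ell'(\Lambda)=0$, there are $k$ and $C$, and linear functionals $c_{\gamma,l}$ bounded in the $C^k$ norm, such that*
$$\Big|\varphi_G(x)-\sum_{\gamma<\Lambda}\ \sum_{0\le l<\ell'(\gamma)}c_{\gamma,l}(G)\,x^\gamma\log^lx\Big|\le C\|G\|_{C^k}\,x^\Lambda\quad\text{for all }x>0 .$$
*If $\ell'(\gamma)=1$, then $c_{\gamma,0}(G)$ is the residue at $z=-\gamma$ of the meromorphic continuation of $\int_{(0,1)^N}G\prod_i\rho_i^{\beta_i+z-1}d\rho$.*

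*Proof.* Let $\Lambda'$ be the least number above $\Lambda$ with $\ell'(\Lambda')>0$. Taylor's formula in each variable writes $G\prod\rho_i^{\beta_i}$ as a finite sum of terms
$$\prod_{i\in I}\rho_i^{\gamma_i}\cdot R\big((\rho_i)_{i\notin I}\big),$$
where $\gamma_i\in\beta_i+\mathbb N_0$, $\gamma_i<\Lambda$, and $|R|\le C\|G\|_{C^k}\prod_{i\notin I}\rho_i^{\Lambda'}$.

The function $\varphi_G$ is a push-forward under multiplication, with respect to the measures $d\rho_i/\rho_i$. If $I\ne\{1,\dots,N\}$, the push-forward of $R$ is $O(x^{\Lambda'}(1+|\log x|)^N)=O(x^\Lambda)$ on $(0,1)$. Otherwise we start from a multiple of $x^{\gamma_1}$. Each further factor $\rho_i^b$, with $b=\gamma_i$, acts by
$$f\mapsto x^b\int_x^1y^{-b}f(y)\,\frac{dy}y .$$
This operator sends $O(x^\Lambda)$ to a multiple of $x^b$ plus $O(x^\Lambda)$. It sends $x^\gamma\log^lx$ to a multiple of $x^b$ plus $x^\gamma$ times a polynomial in $\log x$. That polynomial has degree $l$ if $\gamma\ne b$, and degree $l+1$ if $\gamma=b$.

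This proves the estimate for $x<1$. For $x\ge1$ it holds because $\varphi_G=0$ and all exponents are less than $\Lambda$. Finally, the integral in the last assertion equals $\int_0^1\varphi_G(x)x^{z-1}dx$, whose residue at $-\gamma$ is $c_{\gamma,0}(G)$. ∎

## 4. Proof of Theorem 1

**Step 1: large jumps.** The number of jumps of $S$ of size at least $1$ in $[0,t]$ is Poisson with mean $ct$. Their sizes are independent with law $c^{-1}\nu|_{[1,\infty)}$, and they are independent of the smaller jumps.

Add to the jumps (5) another $k$ independent jumps $s'_1,\dots,s'_k$ with this law, at times $tU'_1,\dots,tU'_k$ with $U'_i$ independent and uniform. Let $\mathcal R_t^k$ be the resulting closed range. Since $\mathbb P(s_1<1)=e^{-ct}$, formula (6) becomes
$$Z(t)=\sum_{k\ge0}\frac{(ct)^k}{k!}Z_k(t),\qquad Z_k(t)=\mathbb E\big[1_{\{s_1<1\}}\operatorname{Tr}K(\mathcal R_t^k)\big].\tag{8}$$
By (4), the $Z_k$ with $k\ge1$ are uniformly bounded. It therefore suffices to expand each $Z_k$. The same reduction applies to $Q$, with $0\le Q_k\le|\Omega|$.

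**Step 2: ratio variables.** Fix $k\ge0$ and $N\ge1$. Put
$$\rho_1=\sqrt{s_1},\qquad\rho_i=\sqrt{s_i/s_{i-1}}=(\tau_{i-1}/\tau_i)^{1/\alpha}\quad(2\le i\le N).$$
Then $\epsilon_i=\sqrt{s_i}$, and in particular
$$\epsilon_N=\rho_1\cdots\rho_N=(ct/\tau_N)^{1/\alpha}.\tag{9}$$
Let $\omega$ consist of $(\tau_j)_{j\ge N}$ and all the $U_i$, $U'_i$ and $s'_i$. Its law does not depend on $t$.

Given $\omega$, the numbers $\tau_1/\tau_N,\dots,\tau_{N-1}/\tau_N$ are uniform order statistics. Hence $\rho_2,\dots,\rho_N$ are independent of each other and of $\omega$, and $\rho_i$ has density $\beta_i\rho^{\beta_i-1}$ on $(0,1)$, where
$$\beta_i=(i-1)\alpha\qquad(2\le i\le N).$$
Set $\beta_1=-d$ for $Z_0$. Set $\beta_1=0$ for $Z_k$ with $k\ge1$, and for every $Q_k$.

The remaining jumps are $s_j=\epsilon_N^2(\tau_N/\tau_j)^{1/r}$, $j>N$. Put $\sigma=\sum_{j>N}(\tau_N/\tau_j)^{1/r}$. Given $\tau_N$, the summands form a Poisson process on $(0,1)$ with intensity $\tau_N\,r\,s^{-1-r}ds$. The $p$-th conditional cumulant of $\sigma$ is thus $\tau_Nr/(p-r)$, so $\sigma$ has all moments.

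**Step 3: smoothness.** Call the jumps $s_1,\dots,s_N,s'_1,\dots,s'_k$ *marked*. They cut $\mathcal R_t^k$ into $N+k+1$ pieces, which we call clusters. For the trace, we join the last cluster to the first, using (3) and cyclicity.

The $j$-th cluster is a translate of $\eta_j^2R_j$, where $\eta_j=\epsilon_N\sqrt{\sigma_j}$. Here $R_j\in\mathfrak R$ and $0<\sigma_j\le\sigma$ depend only on $\omega$. By (3), the trace or heat content of $K(\mathcal R_t^k)$ equals
$$\Phi(\rho;\omega)=\int\prod_jp_{s(j)}(y_j,x_{j+1})\ \prod_j\mu_{R_j,\eta_j}(dx_j,dy_j),\tag{10}$$
where $s(j)$ is the marked jump between clusters $j$ and $j+1$. The clusters form a cycle for the trace and a path for the heat content. Formula (10) defines $\Phi$ for all $\rho\in(0,1]^N$ and does not otherwise involve $t$.

We claim that there is $G_\omega\in C^\infty([0,1]^N)$ such that, for every $p$,
$$\|G_\omega\|_{C^p}\le C_p(1+\sigma)^{C_p},\qquad\big|\Phi(\rho;\omega)-\rho_1^{\beta_1}G_\omega(\rho)\big|\le C_p(1+\sigma)^{C_p}\epsilon_N^p.\tag{11}$$

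To prove this, replace each $\mu_{R_j,\eta_j}$ by its model from Lemma 5, using independent data $\Psi_j^\pm,w_j$. The integrand in (10) is at most $C\epsilon_N^{-dN}$, and all the measures have bounded mass. The error is therefore $O(\epsilon_N^{-dN}(\epsilon_N\sqrt\sigma)^{p'})$ for every $p'$. This is of the size allowed in (11).

The new expression is the expectation of an integral over one point $z_j\in\Omega$ for each cluster. Write $\Psi^\pm_j(\eta,z)=z+\eta\,\psi_j^\pm(\eta,z)$. The $C^p$ norm of $\psi_j^\pm$ is bounded by a multiple of the $C^{p+1}$ norm of $\Psi_j^\pm$. If $s(j)=s_i$ with $i\le N$, Lemma 4 writes the corresponding factor as
$$\epsilon_i^{-d}\,\kappa\Big(\epsilon_i,\Psi_j^+,\Psi_{j+1}^-,\ \xi_i+\rho_{i+1}\cdots\rho_N\big(\sqrt{\sigma_{j+1}}\,\psi^-_{j+1}-\sqrt{\sigma_j}\,\psi_j^+\big)\Big),$$
where $\xi_i=(z_{j+1}-z_j)/\epsilon_i$, and maps with index $j$ are evaluated at $(\eta_j,z_j)$.

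Regard $\xi_i$ as a free variable. The $\kappa$-factor is then smooth in $(\rho,z)$, with values in Schwartz functions of $\xi_i$. Translation increases Schwartz seminorms at most polynomially. So each seminorm of this factor is bounded by a polynomial in $\sqrt\sigma$ and finitely many norms of the $\Psi_j^\pm$. The weights $w_j$ and the factors coming from the $s'_i$ are smooth in $(\rho,z)$ with bounds of the same kind, uniformly in $s'_i\ge1$.

Take the expectation over the data $\Psi_j^\pm,w_j$. We obtain an integral as in Lemma 6, whose amplitude has seminorms polynomially bounded in $\sigma$. The vertices are the clusters, and the edges correspond to $s_1,\dots,s_N$. For $Z_0$ the graph is a single cycle, and Lemma 6(b) applies. In all other cases it has no cycle, and Lemma 6(a) applies. This proves (11).

**Step 4: averaging.** Integrate over $\rho_2,\dots,\rho_N$. By (9) and (11), for $0<\Lambda<N\alpha$,
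$$Z_k(t)=\alpha^{N-1}(N-1)!\ \mathbb E\,\varphi_{G_\omega}\big((ct/\tau_N)^{1/\alpha}\big)+O(t^{\Lambda/\alpha}).\tag{12}$$
Here we used
$$\mathbb E\big[(1+\sigma)^C\,\tau_N^{-\gamma/\alpha}\,|\log\tau_N|^l\big]<\infty\qquad(\gamma<N\alpha).\tag{13}$$
This follows from Hölder's inequality, because $\tau_N$ has the Gamma law of shape $N$.

Choose $\Lambda$ outside the progressions $\beta_i+\mathbb N_0$, and insert Lemma 7 in (12). By (11) and (13), we may take expectations term by term, including in the remainder. Thus $Z_k$ has an expansion up to $O(t^{\Lambda/\alpha})$ in the functions $t^{\gamma/\alpha}\log^lt$ with $l<\ell'(\gamma)$.

For $k=0$, the progressions $\beta_i+\mathbb N_0$ are the first $N$ in (1). For $k\ge1$, the factor $t^k$ in (8) shifts them to
$$k\alpha+\mathbb N_0,\ \dots,\ (k+N-1)\alpha+\mathbb N_0,$$
which are again distinct members of (1). Since $N$ and $\Lambda$ can be arbitrarily large, this proves the theorem for $Z$. The proof for $Q$ is the same, with $\beta_1=0$ throughout. ∎

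## 5. Proof of Theorem 3

**(a)** By (8), $b_{n,0}$ is the sum over $0\le k\le n$ of $c^k/k!$ times the coefficient of $t^m$ in $Z_k$, where $m=n-k$. We use Section 4 with $N=m+1$.

Let $\rho_N\to0$ with $\rho'=(\rho_1,\dots,\rho_m)$ fixed. The cluster operators and $P_{s_N}$ tend strongly to the identity. The other $n\ge1$ factors are fixed trace class operators. By (11),
$$\Theta_\omega(\rho'):=\big(\rho_1^{\beta_1}G_\omega\big)(\rho',0)$$
is therefore the trace of the product of $P_{s_1},\dots,P_{s_m},P_{s'_1},\dots,P_{s'_k}$, taken in the order of their times. This order is uniformly random, and $\Theta_\omega$ is independent of $\tau_N$. Put
$$\mathcal M_k(z_1,\dots,z_m)=\mathbb E\int_{(0,1)^m}\Theta_\omega(\rho')\prod_{i\le m}\rho_i^{z_i-1}\,d\rho' .$$
By Taylor's formula and (11), this function is meromorphic on $\mathbb C^m$, with poles only where some $z_i$ is an integer.

Since $\alpha$ is irrational, $m\alpha$ belongs to $\beta_i+\mathbb N_0$ only for $i=N$. The residue in Lemma 7 thus comes from $\rho_N=0$. As $\mathbb E\tau_{m+1}^{-m}=1/m!$, formula (12) shows that the coefficient of $t^m$ in $Z_k$ is
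$$(c\alpha)^m\,\mathcal M_k\big(-m\alpha,\,-(m-1)\alpha,\,\dots,\,-\alpha\big).\tag{14}$$

On the other hand, for large $\operatorname{Re}w$,
$$T_n(w)=\int_{(0,\infty)^n}\operatorname{Tr}(P_{s_1}\cdots P_{s_n})\prod_i\min(s_i,1)^w\,\nu(ds_i).$$
Split this integral according to the number $k$ of variables that are at least $1$, and order the other $m$ variables. With $s=\epsilon^2$ we have $\nu(ds)=c\alpha\,\epsilon^{-\alpha}d\epsilon/\epsilon$. Passing to ratios gives
$$T_n(w)=n!\sum_{k=0}^n\frac{c^k}{k!}(c\alpha)^m\,\mathcal M_k\big(m(2w-\alpha),\,(m-1)(2w-\alpha),\,\dots,\,2w-\alpha\big).$$
This is meromorphic and regular at $w=0$. Comparison with (14) gives $b_{n,0}=T_n(0)/n!$. The formula for $\Omega_1\cup\Omega_2$ follows because $J_w$ is entire in $w$ on $\overline\Omega_1\times\overline\Omega_2$.

**(b)** On $\Omega=\Omega_1\cup\Omega_2$, the operator $A$ is $A_1\oplus A_2$ minus an off-diagonal operator with blocks $J_{12},J_{21}$. These blocks have the smooth positive kernel $J$ and are trace class. Duhamel's series gives
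$$Z_\Omega-Z_{\Omega_1}-Z_{\Omega_2}=t\int_0^t\operatorname{Tr}\big(e^{-sA_1}J_{12}\,e^{-(t-s)A_2}J_{21}\big)\,ds+O(t^3).$$
The kernel $k^i_s$ of $e^{-sA_i}$ is symmetric. It is bounded by the free stable kernel, hence by $Cs|x-y|^{-d-\alpha}$. For smooth $f$ it follows that
$$\iint k_s^i\,[f(x,y)-f(x,x)]=\tfrac12\iint k^i_s\,[f(x,y)+f(y,x)-f(x,x)-f(y,y)]=O(s),$$
because the last bracket is $O(|x-y|^2)$. Apply this to both semigroups. With $u_i(s)=e^{-sA_i}1$, the trace above equals
$$\iint_{\Omega_1\times\Omega_2}J(x,y)^2\,u_1(s,x)\,u_2(t-s,y)\,dx\,dy+O(t).$$

For $\alpha>1$ it is known that $\int_{\Omega_i}(1-u_i(s))\asymp s^{1/\alpha}$ as $s\to0$; see [PS, Theorem 1.1], and [Pa] for $d=1$. Also $J^2$ is bounded above and below on $\Omega_1\times\Omega_2$, and
$$1-u_1\le1-u_1u_2\le(1-u_1)+(1-u_2).$$
Since $2+1/\alpha<3$, we conclude that
$$t^2\iint_{\Omega_1\times\Omega_2}J^2-\big(Z_\Omega-Z_{\Omega_1}-Z_{\Omega_2}\big)\asymp t^{2+1/\alpha}.$$
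Comparison with (2) proves (b). ∎

## 6. Proof of Theorem 2

This section uses only Section 2, which applies unchanged to $C^{1,1}$ sets.

Put $h=t^{1/\alpha}$ and $T=S_1$. Given $S$, let $\mathsf b$ be the bridge of $B$ from $0$ to $0$ of duration $T$, and let $\mathcal K=\mathsf b(\mathcal R_1)$. This is a compact set containing $0$. Put
$$\|\mathcal K\|=\max_{\zeta\in\mathcal K}|\zeta|,\qquad\mathbf E[\,\cdot\,]=\mathbb E\big[(4\pi T)^{-d/2}\,\cdot\,\big].$$
All negative moments of $T$ are finite. Since $d\ge2$, we get $\mathbf E\|\mathcal K\|^2\le C\,\mathbb ET^{1-d/2}<\infty$.

The sets $\mathcal R_t$ and $h^2\mathcal R_1$ have the same law. So (6) and Brownian scaling give
$$Z(t)=h^{-d}\,\mathbf E\,\big|\{x:x+h\mathcal K\subset\Omega\}\big|.\tag{15}$$

**Step 1: expansion of the volume.** Fix $y\in\partial\Omega$, with inner normal $\mathbf n$. Near $y$, the set $\Omega$ is the region above the graph of a function $\psi_y$ on the tangent plane. We have $|\psi_y(x')|\le C|x'|^2$ uniformly in $y$. For almost every $y$,
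$$\psi_y(x')=\tfrac12\mathrm{II}_y(x',x')+o(|x'|^2),\qquad\operatorname{tr}\mathrm{II}_y=H(y).$$
Write $\zeta'$ for the tangential part of $\zeta$.

Let $\delta>0$ be small, and suppose that $h\|\mathcal K\|<\delta$. Every point of $\Omega$ at distance at least $\delta$ from the boundary lies in the set in (15). For $0<u<\delta$, the point $y+u\mathbf n$ lies in that set exactly when
$$u>u^*(y):=\max_{\zeta\in\mathcal K}\big(\psi_y(h\zeta')-h\,\zeta\cdot\mathbf n\big).$$
Here $0\le u^*\le h\|\mathcal K\|$. Hence the volume in (15) is
$$|\Omega|-\int_{\partial\Omega}\int_0^{u^*(y)}\det(1-u\,\mathrm{II}_y)\,du\,dy .$$

Put $m=\max_{\mathcal K}(-\zeta\cdot\mathbf n)$. The support function of a compact set is differentiable in almost every direction, and the law of $\mathcal K$ is orthogonally invariant. For each fixed $y$, the maximizer $\zeta_*$ defining $m$ is therefore almost surely unique. It follows that, for almost every $y$ and almost surely,
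$$u^*=hm+\tfrac12h^2\,\mathrm{II}_y(\zeta_*',\zeta_*')+o(h^2).$$
We also have the uniform bound $|u^*-hm|\le Ch^2\|\mathcal K\|^2$.

On the event $h\|\mathcal K\|\ge\delta$, the volume in (15), $|\Omega|$ and $hm$ are all $O(h^2\|\mathcal K\|^2)$. This event thus contributes $o(h^2)$. By dominated convergence,
$$h^dZ(t)=|\Omega|\,\mathbf E1-h|\partial\Omega|\,\mathbf Em+\frac{h^2}2\int_{\partial\Omega}\mathbf E\big[Hm^2-\mathrm{II}(\zeta'_*,\zeta'_*)\big]+o(h^2).$$

For $j=1,2$, let $v_j$ be the $j$-dimensional volume of the convex hull of the projection of $\mathcal K$ onto a fixed $j$-plane. Put $v_0=1$. Then $\mathbf Em=\frac12\mathbf Ev_1$.

Let $e$ be a unit tangent vector at $y$. Orthogonal invariance gives $\mathbf E\,\mathrm{II}(\zeta'_*,\zeta'_*)=H\,\mathbf E(\zeta_*\cdot e)^2$. A planar convex body with support function $g(\theta)$ has area $\frac12\int_0^{2\pi}(g^2-g'^2)\,d\theta$. For the projection onto the plane spanned by $\mathbf n$ and $e$, the values of $g$ and $|g'|$ in the direction $-\mathbf n$ are $m$ and $|\zeta_*\cdot e|$. Hence $\mathbf Ev_2=\pi\,\mathbf E[m^2-(\zeta_*\cdot e)^2]$, and
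$$h^dZ(t)=\mathbf Ev_0\,|\Omega|-\frac{\mathbf Ev_1}{2}\,|\partial\Omega|\,h+\frac{\mathbf Ev_2}{2\pi}\,h^2\!\int_{\partial\Omega}H+o(h^2).\tag{16}$$

**Step 2: the mean volumes.** We use a formula of Barndorff-Nielsen and Baxter [BB], in the form given in [VZ, Corollary 2]. For a random walk $\Sigma_0=0,\Sigma_1,\dots,\Sigma_n$ in $\mathbb R^j$ with absolutely continuous increments,
$$\mathbb E\operatorname{Vol}_j\operatorname{conv}(\Sigma_0,\dots,\Sigma_n)=\frac1{j!}\sum_{\substack{i_1,\dots,i_j\ge1\\ i_1+\dots+i_j\le n}}\frac{\mathbb E|\det(D_1,\dots,D_j)|}{i_1\cdots i_j}.\tag{17}$$
Here $D_1,\dots,D_j$ are the increments over consecutive blocks of lengths $i_1,\dots,i_j$.

Formula (17) extends to all exchangeable increments. Indeed, symmetrize the difference of the two integrands over permutations of the increments. The result is a continuous symmetric function. It is annihilated by $\mu^{\otimes n}$ for every compactly supported absolutely continuous probability measure $\mu$. By polarization, it vanishes identically.

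Under $\mathbf E$, the projections of $\mathsf b(S_{i/n})$, $0\le i\le n$, have exchangeable increments. Let $T_1,\dots,T_j$ be the increments of $S$ over the blocks, and put $T_0=T-T_1-\dots-T_j$. Given $S$, the rows of the matrix $(D_1,\dots,D_j)$ are independent centered Gaussian vectors with covariance $2(T_a\delta_{ab}-T_aT_b/T)$. This covariance has determinant $2^jT_0\cdots T_j/T$.

For a standard Gaussian $j\times j$ matrix, the mean of $|\det|$ is $\sqrt{2/\pi}$ if $j=1$, and $1$ if $j=2$. Hence
$$\mathbb E\big[|\det(D_1,\dots,D_j)|\ \big|\ S\big]=g_j\sqrt{T_0\cdots T_j/T},\qquad g_1=\frac2{\sqrt\pi},\quad g_2=2 .$$
Letting $n\to\infty$ in (17) gives
$$\mathbf Ev_j=\frac{g_j}{j!\,(4\pi)^{d/2}}\int\mathbb E\Big[\sqrt{T_0\cdots T_j}\;T^{-(d+1)/2}\Big]\frac{du_1\cdots du_j}{u_1\cdots u_j}.\tag{18}$$
The integral is over $u_0,\dots,u_j>0$ with $u_0+\dots+u_j=1$. The $T_a$ are independent, with the laws of $S_{u_a}$, and $T=\sum_aT_a$.

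To justify the limit, note first that the discrete hull volumes converge to $v_j$ and are bounded by $C\|\mathcal K\|^j$. The expectation in (18) is continuous in $u$, by domination by $T^{(j-d)/2}$. It is at most
$$\mathbb E\big[(T_1\cdots T_j)^{r/4}\,T^{(j-d)/2-jr/4}\big]\le C(u_1\cdots u_j)^{1/4},$$
by the Cauchy–Schwarz inequality and $\mathbb ES_u^{r/2}=Cu^{1/2}$. So the Riemann sums converge. Formula (18) also holds for $j=0$, with $g_0=1$.

**Step 3: evaluation.** Put $f(y)=\mathbb E[\sqrt{S_y}\,e^{-S_y}]$. By scaling,
$$\mathbb E\big[\sqrt{S_u}\,e^{-\lambda S_u}\big]=\lambda^{-1/2}f(u\lambda^r).$$
Insert
$$T^{-(d+1)/2}=\frac1{\Gamma(\frac{d+1}2)}\int_0^\infty\lambda^{(d+1)/2}e^{-\lambda T}\,\frac{d\lambda}\lambda .$$
The integral in (18) becomes
$$\frac1{\Gamma(\frac{d+1}2)}\iint u_0\,\lambda^{(d-j)/2}\prod_{a=0}^j\frac{f(u_a\lambda^r)}{u_a}\ du_1\cdots du_j\,\frac{d\lambda}\lambda .$$
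By symmetry, the first factor $u_0$ may be replaced by $1/(j+1)$. Substituting $y_a=u_a\lambda^r$ then gives
$$\frac1{(j+1)\,r\,\Gamma(\frac{d+1}2)}\int_{(0,\infty)^{j+1}}(y_0+\dots+y_j)^{(d-j)/\alpha}\prod_{a=0}^jf(y_a)\frac{dy_a}{y_a}.$$
The substitution $x=y^{1/r}S_1$ shows that $f(y)\,dy/y$ is $r\sqrt\pi$ times the law of $(\mathsf g/S_1)^r$. Therefore
$$\mathbf Ev_j=g_j\,\pi^{j/2}\,C_j .$$
For $j=0,1,2$, the factor $g_j\pi^{j/2}$ equals $1$, $2$, $2\pi$. Thus (16) is the stated expansion.

If $d=j=2$, the expectation in the definition of $C_j$ equals $1$, so $C_2=r^2/(12\pi)$. Since $\int_{\partial\Omega}H=2\pi\chi(\Omega)$, the constant term is $r^2\chi(\Omega)/6=\alpha^2\chi(\Omega)/24$. ∎

## 7. Closed manifolds: Anghel's conjecture

In this section, $L$ is any non-negative self-adjoint generalized Laplacian on a Hermitian bundle over a closed manifold $M$. Let $M^r_{\rm heat}$ be the blow-up of $\{0\}\times\operatorname{Diag}$ in $[0,\infty)\times M\times M$, where $[0,\infty)$ carries the smooth coordinate $t^{1/\alpha}$. For $r=1/2$ this is the space used in [An].

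**Proposition 8.** *For every $r\in(0,1)$, the kernel $h_t$ of $e^{-tL^r}$ is polyhomogeneous conormal on $M^r_{\rm heat}$. At the lateral face, the possible exponents are $k\alpha+j$ with $k\ge1$ and $j\ge0$, and there are no logarithms. At the front face, they are these exponents and the integers $j-d$, $j\ge0$. At most one power of the logarithm occurs, and only at exponents common to the two families.*

*Proof.* The law of $\sqrt{S_t}$ is $F(t\epsilon^{-\alpha})\,d\epsilon/\epsilon$, where $F$ is entire and $F(0)=0$ [Fe, XVII.6]. The density of $S_1$ is smooth on $\mathbb R$ and vanishes on $(-\infty,0]$. Hence $F$ and its derivatives decrease rapidly at $+\infty$. We have
$$h_t=\int_0^\infty p_{\epsilon^2}\,F(t\epsilon^{-\alpha})\,\frac{d\epsilon}\epsilon .$$
The part $\epsilon\ge1$ is $t$ times a smooth function of $(t,x,y)$. Away from the diagonal, the same is true of the whole integral.

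Near the diagonal, use local coordinates and a trivialization, and put $\xi=y-x$. As in Lemma 4, $p_{\epsilon^2}=\epsilon^{-d}\kappa(\epsilon,x,\xi/\epsilon)$, where $\kappa$ is smooth and is Schwartz in its last variable. Expand $\kappa$ in its first variable to order $K$, with coefficients $\kappa_j$. The remainder contributes $t$ times a $C^{K'}$ function of $(t,x,\xi)$, where $K'\to\infty$ as $K\to\infty$. By Taylor's formula, this contribution has the required expansions to an order that tends to infinity with $K$.

It remains to treat
$$u_j=\int_0^1\epsilon^{j-d}\,\kappa_j(x,\xi/\epsilon)\,F(t\epsilon^{-\alpha})\,\frac{d\epsilon}\epsilon .$$
The function $u_j/t$ is smooth away from $(t,\xi)=(0,0)$. Use polar coordinates $(t^{1/\alpha},\xi)=\varrho\,(\omega_0,\omega')$, so that $\varrho\partial_\varrho=\alpha t\partial_t+\xi\cdot\partial_\xi$. Integration by parts in $\epsilon$ gives
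$$(\varrho\partial_\varrho+d-j)\,u_j=-\kappa_j(x,\xi)F(t).$$
Hence
$$u_j=\varrho^{j-d}\Big(u_j\big|_{\varrho=1}+\int_\varrho^1s^{d-j}\,\kappa_j(x,s\omega')\,F(s^\alpha\omega_0^\alpha)\,\frac{ds}s\Big).$$
Insert the Taylor expansions of $\kappa_j$ and $F$ at $0$, and integrate. This gives an expansion in $\varrho^{j-d}$ and $\varrho^{k\alpha+l}$, with $k\ge1$ and $l\ge0$. One logarithm appears when $k\alpha+l=j-d$.

Each coefficient, and the remainder, is $\omega_0^\alpha$ times a smooth function of $(\omega_0^\alpha,\omega',x)$. The remainder estimates persist under differentiation in these variables and under $\varrho\partial_\varrho$. This is the required joint expansion at the two faces. ∎
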